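\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\subs}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cplt}{\rightrightarrows}

\title{Bounded-degree acyclic digraphs in tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for fixed $\Delta$, every tournament on $2^{(\log n)^{1+o(1)}}$ vertices contains every acyclic digraph with $n$ vertices and maximum degree $\Delta$. The previous bound, due to Fox, He and Wigderson, was $2^{O((\log n)^2)}$, and the exponent $1$ is best possible. The main step is an Erd\H{o}s--Hajnal type theorem: if an $N$-vertex graph contains neither a fixed comparability graph nor its complement as an induced subgraph, then it has a clique or an independent set of size $2^{(\log N)^{1-o(1)}}$. In particular, this holds whenever a permutation graph is excluded. We also prove that a polynomial bound in the first result would imply the Erd\H{o}s--Hajnal conjecture for all permutation graphs.
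\end{abstract}

\section{Introduction}

A digraph appears in all large tournaments if and only if it is acyclic. The \emph{oriented Ramsey number} $\vec r(D)$ of an acyclic digraph $D$ is the least $N$ such that every $N$-vertex tournament contains a copy of $D$. For a directed path on $n$ vertices it equals $n$, while for the transitive tournament it is exponential in $n$~\cite{EM}.

Buci\'c, Letzter and Sudakov~\cite{BLS} asked whether $\vec r(D)$ is linear when $D$ has bounded degree. Dragani\'c et al.~\cite{DDF} proved this for powers of paths, and Gir\~ao, Kor\'andi and Scott~\cite{GKS} showed that $2^{O(k)}$ disjoint $k$-th powers of paths suffice to cover any tournament. Linear bounds have since been found for wider classes of digraphs in which all edges are short in a suitable sense~\cite{BMSW2,MW}. In general, however, the answer is negative. Let $r_\Delta(n)$ be the maximum of $\vec r(D)$ over acyclic digraphs with $n$ vertices and maximum (total) degree at most $\Delta$.

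\begin{theorem}[Fox, He and Wigderson~\cite{FHW}]\label{thm:FHW}
For every $\Delta\ge2$ and all large $n$,
\[ n^{\Omega(\Delta^{2/3}/\log^{5/3}\Delta)}\le r_\Delta(n)\le 2^{O_\Delta((\log n)^2)}. \]
\end{theorem}

They raised the problem of closing this gap, and in particular of deciding whether $r_\Delta(n)$ is polynomial. In this paper, we show that it is nearly polynomial. We do so by reducing the problem to a case of the Erd\H{o}s--Hajnal conjecture, and proving an approximate form of that case. The next two subsections describe these results.

\subsection{Embedding digraphs of bounded degree}

Our main result determines the power of $\log n$ in Theorem~\ref{thm:FHW}.

\begin{theorem}\label{thm:main}
For every $\Delta$ and $\eps>0$ there is $A$ such that $r_\Delta(n)\le 2^{A(\log n)^{1+\eps}}$ for all $n\ge2$. Hence $r_\Delta(n)=2^{(\log n)^{1+o(1)}}$ for every fixed $\Delta$.
\end{theorem}

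The closest variants of the problem behave differently. If the edges of the tournament are $2$-coloured and we want a monochromatic copy, then $2^{(\log n)^{2-o(1)}}$ vertices may be needed already for $\Delta=3$~\cite{FHW}, and the same is true for ordered Ramsey numbers of matchings~\cite{CFLS}. If we only bound the degeneracy of $D$, then $\vec r(D)$ can be superpolynomial, as shown by Brada\v{c}, Morawski, Sudakov and Wigderson~\cite{BMSW1}.

We do not settle whether $r_\Delta(n)$ is polynomial for every $\Delta$, but our reduction does give a polynomial bound in two cases.

\begin{proposition}\label{prop:poly}
Let $D$ be an acyclic digraph with $n$ vertices and maximum degree $\Delta$. If $\Delta\le5$, or if the underlying graph of $D$ is bipartite, then $\vec r(D)\le n^{O_\Delta(1)}$.
\end{proposition}

\subsection{Excluding a comparability graph and its complement}

A graph is \emph{$H$-free} if it has no induced copy of $H$, and a set of vertices is \emph{homogeneous} if it is a clique or an independent set. The Erd\H{o}s--Hajnal conjecture~\cite{EH} for $H$ states that every $H$-free graph on $N$ vertices has a homogeneous set of size $N^c$, where $c=c(H)>0$. For general $H$, the best known lower bound is $2^{c\sqrt{\log N\log\log N}}$, due to Buci\'c, Nguyen, Scott and Seymour~\cite{BNSS}. Nguyen, Scott and Seymour proved a polynomial bound for graphs of bounded VC-dimension~\cite{NSS6}, and the bound $2^{(\log N)^{1-o(1)}}$ when $H$ is a path~\cite{NSS5}. Very recently, the conjecture for paths was proved by Nguyen~\cite{N} and by Huang, Zhou and Zhou~\cite{HZZ}.

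The \emph{comparability graph} of a poset joins two elements when they are comparable. Theorem~\ref{thm:main} will follow from our second result.

\begin{theorem}\label{thm:EH}
For every comparability graph $H$ and $\eps>0$ there is $A$ such that the following holds for all $t\ge2$. Every graph on at least $2^{A(\log t)^{1+\eps}}$ vertices that is both $H$-free and $\overline H$-free has a homogeneous set of size $t$.
\end{theorem}

The \emph{permutation graph} of a permutation $\pi$ joins $i<j$ when $\pi(i)>\pi(j)$. Paths are examples. If $H_0$ is a permutation graph, then the disjoint union $H$ of $H_0$ and $\overline{H_0}$ is a comparability graph, and both $H$ and $\overline H$ contain $H_0$. So Theorem~\ref{thm:EH} extends the bound $2^{(\log N)^{1-o(1)}}$ from paths to all permutation graphs.

Our last result shows that the connection runs in both directions. To our knowledge, its conclusion is open.

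\begin{theorem}\label{thm:converse}
If $r_\Delta(n)\le n^{O_\Delta(1)}$ for every $\Delta$, then the Erd\H{o}s--Hajnal conjecture holds for every permutation graph.
\end{theorem}

Section~\ref{sec:tools} contains our tools. We prove Theorem~\ref{thm:EH} in Section~\ref{sec:EH}, Theorem~\ref{thm:main} and Proposition~\ref{prop:poly} in Section~\ref{sec:embed}, and Theorem~\ref{thm:converse} in Section~\ref{sec:converse}. Constants are chosen for convenience throughout.

\section{Tools}\label{sec:tools}

Logarithms have base $2$, and $[p]=\{1,\dots,p\}$. In this section and the next, $G$ is a graph. A non-empty set $R\subs V(G)$ is \emph{$g$-restricted} if $G[R]$ or its complement has at most $2^{-g}\binom{|R|}2$ edges. A set $Y$ is \emph{$(g,E)$-good} if it has a $g$-restricted subset of size at least $2^{-Eg}|Y|$.

As in the iterative sparsification method of~\cite{NSS5,NSS6}, we will use restricted sets to find more strongly restricted ones. The aim is to increase $g$ while $E$ grows very slowly. We will show that the only obstruction is the presence of sparse expanding pairs at many scales at once, and that these force $H$ or $\overline H$.

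\subsection{Two known results}

The first result will start our iteration.

\begin{theorem}[Buci\'c, Nguyen, Scott and Seymour~\cite{BNSS}]\label{thm:BNSS}
For every graph $H$ there is $c$ such that for all large $g$, the vertex set of every non-empty $H$-free graph is $(g,cg/\log g)$-good.
\end{theorem}

An \emph{ordered poset} is a partial order $\prec$ on a set $[p]$ such that $i\prec j$ implies $i<j$. A \emph{copy} of one ordered poset in another is given by an increasing map that preserves both comparability and incomparability. Ordered posets form a Ramsey class~\cite{NR,PTW}. Applying this once for each of the two kinds of pair gives the following.

\begin{theorem}\label{thm:ramsey}
For every ordered poset $P_0$ there is an ordered poset $P$ such that every $2$-colouring of the pairs of elements of $P$ has a copy of $P_0$ in which all comparable pairs have the same colour and all incomparable pairs have the same colour.
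\end{theorem}

\subsection{Expanders and blockades}

An \emph{$L$-blockade} is a family of disjoint vertex sets, called \emph{blocks}, such that in one of $G$ and $\overline G$, the edge density between every two blocks is at most $2^{-L}$.

\begin{definition}
A \emph{$(g,L,w)$-expander} is a pair $(U,S)$ of disjoint vertex sets with $1\le|S|\le2^L$, together with a choice of $G$ or $\overline G$, such that in the chosen graph:
\begin{enumerate}[(E1)]
\item every $u\in U$ has at most $2^{-5g}|S|$ neighbours in $S$;
\item for every $C\subs S$ with $|C|\le2^{-2g}|S|$, at most $w$ vertices $u\in U$ satisfy $N(u)\cap S\subs C$.
\end{enumerate}
A set \emph{contains} the expander if it contains $U\cup S$.
\end{definition}

\begin{lemma}\label{lem:expander}
Let $g$ be sufficiently large, let $L\ge g$, and let $R$ be a $6g$-restricted set with $2^{11L}\le|R|\le2^{2^L}w$. Then $R$ contains either a $(g,5L,w)$-expander $(U,S)$ with $|U|\ge|R|/4$, or an $L$-blockade with at least $2^{g-3}$ blocks, each of size at least $2^{-g}w$.
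\end{lemma}
\begin{proof}
We may assume that $G[R]$ has at most $2^{-6g}\binom{|R|}2$ edges. Call $R'\subs R$ \emph{rich} if for every $A\subs R'$ with $|A|>w$, at least $2^{-g}|R'|$ vertices of $R'$ have at least $2^{-2L}|A|$ neighbours in $A$.

Start with $R'=R$. As long as $|R'|\ge|R|/2$ and $R'$ is not rich, take a set $A$ that witnesses this and a subset $A'\subs A$ of size $\lceil2^{-g}|A|\rceil$. Delete from $R'$ the set $A'$ and all vertices with at least $2^{-2L}|A|$ neighbours in $A$. This deletes at most $3\cdot2^{-g}|R|$ vertices, and every remaining vertex has at most $2^{-L}|A'|$ neighbours in $A'$. If we reach $|R'|<|R|/2$, then the sets $A'$ form the required blockade.

So suppose that $R'$ is rich and $|R'|\ge|R|/2$. Choose $m=\lfloor2^{5L}\rfloor$ vertices $s_1,\dots,s_m\in R'$ uniformly and independently, and let $S$ be the set they form. They are distinct with probability at least $1-2^{1-L}$. The expected number of pairs $(u,i)$ with $u\in R'$ adjacent to $s_i$ is at most $2^{1-6g}m|R|$. So with probability at least $1-2^{4-g}$, at most $|R|/8$ vertices of $R'$ have more than $2^{-5g}m$ neighbours in $S$. Removing these vertices and $S$ from $R'$ then leaves a set $U$ of size at least $|R|/4$ that satisfies (E1).

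For (E2), fix $I\subs[m]$ with $|I|\le2^{-2g}m$. Reveal the vertices $s_i$ with $i\notin I$ in turn, and let $A$ be the set of vertices of $R'$ with no neighbour among those revealed so far. Call a step successful if $|A|\le w$ before it, or if it removes at least $2^{-2L}|A|$ vertices from $A$. As $R'$ is rich, every step succeeds with conditional probability at least $2^{-g}$. By Chernoff's bound, there are at least $2^{-g}m/4$ successes, except with probability at most $\exp(-2^{-g}m/16)$. With this many successes, the final set has size at most $\max\{w,|R|\exp(-2^{-2L-g-2}m)\}=w$. There are at most $(e2^{2g})^{2^{-2g}m}$ choices of $I$, so for large $g$ all the required events hold together with positive probability.
\end{proof}

A real function $\Psi$ on non-empty vertex sets is \emph{monotone} if $\Psi(Z)\le\Psi(Y)$ whenever $Z\subs Y$. The next lemma gives a monotone function that detects blockades.

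\begin{lemma}\label{lem:tau}
Let $s\ge2$ be an integer, and suppose that $G$ has no $L$-restricted set of size $s$. Then there is a monotone function $\tau$ with values in $[0,2L]$ and the following property. If $Y$ contains an $(L+3)$-blockade with $k$ blocks, each of size at least $b\ge2s$, then some $Z\subs Y$ with $|Z|\ge b/2$ satisfies $\tau(Z)\le\tau(Y)-\log k+1$.
\end{lemma}
\begin{proof}
For $|Y|\ge s$, let $2^{-a(Y)}$ and $2^{-\bar a(Y)}$ be the least edge densities of an $s$-subset of $Y$ in $G$ and in $\overline G$, respectively. For $|Y|<s$, put $a(Y)=\bar a(Y)=0$. Both functions are monotone with values in $[0,L)$, and we take $\tau=a+\bar a$.

By symmetry, assume that the blockade is sparse in $G$. If the statement fails, then every set $Z$ consisting of at least half of a block has $a(Z)>a(Y)-\log k+1$. So we can greedily cover at least half of each block by disjoint $s$-sets of density at most $k2^{-a(Y)-1}$. Choose one of these sets from each block, uniformly and independently. The expected number of edges in their union is at most
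\[ k^22^{-a(Y)-1}\binom s2+\binom k2\cdot4s^2\cdot2^{-L-3}\le\big(2^{-a(Y)-1}+2^{-L-1}\big)\binom{ks}2<2^{-a(Y)}\binom{ks}2. \]
By averaging, some $s$-subset of $Y$ has density less than $2^{-a(Y)}$, which is a contradiction.
\end{proof}

\subsection{Critical sets}

Let $\Psi$ be monotone. A non-empty set $Y$ is \emph{$\Psi$-critical} if
\[ \Psi(Y)-\Psi(Z)\le\log(|Y|/|Z|)\qquad\text{for all non-empty }Z\subs Y. \]
Note that if $\Psi'-\Psi$ is monotone, then every $\Psi'$-critical set is $\Psi$-critical. A subset of a critical set need not be critical, but it has a large subset that is critical in a weaker sense.

\begin{lemma}\label{lem:critical}
Every non-empty set $Y$ has a $\Psi$-critical subset $Y'$ with $\log(|Y|/|Y'|)\le\Psi(Y)-\Psi(Y')$. If moreover $Y\subs X$, where $X$ is $\lambda\Psi$-critical and $\lambda\ge2$, then $\log(|Y|/|Y'|)\le\frac2\lambda\log(|X|/|Y|)$.
\end{lemma}
\begin{proof}
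For the first statement, choose a non-empty $Y'\subs Y$ that maximizes $\log|Y'|-\Psi(Y')$. The second follows by rearranging
\[ \log(|Y|/|Y'|)\le\Psi(X)-\Psi(Y')\le\tfrac1\lambda\big(\log(|X|/|Y|)+\log(|Y|/|Y'|)\big).\qedhere \]
\end{proof}

\subsection{Frames and ladders}

\begin{definition}
Let $P$ be an ordered poset on $[p]$. A \emph{$P$-frame} consists of pairwise disjoint sets $\{a_i,b_i\}\subs V(G)$ for $i\in[p]$, where $a_i=b_i$ is allowed, such that:
\begin{enumerate}[(i)]
\item if $i\prec j$, then $a_i$ is adjacent to both of $a_j,b_j$, and $b_i$ is adjacent to neither;
\item if $i$ and $j$ are incomparable, then $G$ contains all or none of the edges between $\{a_i,b_i\}$ and $\{a_j,b_j\}$.
\end{enumerate}
\end{definition}

The point of this definition is that we need not control which alternative occurs in (ii).

\begin{lemma}\label{lem:frame}
For every comparability graph $H$ there is an ordered poset $P$ such that every graph with a $P$-frame has an induced copy of $H$ or $\overline H$.
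\end{lemma}
\begin{proof}
Let $H$ be the comparability graph of an ordered poset $P_0$, and take $P$ from Theorem~\ref{thm:ramsey}. Any $P$-frame contains a $P_0$-frame in which the same alternative of (ii) holds for all incomparable pairs. If the edges are absent, then the vertices $a_i$ induce $H$. If they are present, then the vertices $b_i$ induce $\overline H$.
\end{proof}

We now come to our sufficient condition for a frame. It depends on the number $p$ of elements of $P$ and on a real parameter $\Gamma$, both of which will be clear from the context.

\begin{definition}
A non-empty set $X$ \emph{carries a $(k,F,B)$-ladder} if there are reals $g_j,L_j,F_j$ and integers $M_j$ for $j\in[k]$, with $F_1\le F$ and $F_{k+1}=0$, such that the following hold for every $j\in[k]$, where $w=2^{-B}|X|$.
\begin{enumerate}[(L1)]
\item $\Gamma\le g_j\le L_j$, \ $1\le M_j\le\Gamma/(4p)$, \ $M_jg_j>5F_{j+1}$ \ and \ $M_jL_j\le F_j$.
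\item Every $Y\subs X$ contains a family $\cE_j(Y)$ of at most $2^{F_j}$ $(g_j,L_j,w)$-expanders $(U,S)$ whose sets $U$ cover all but at most $w$ vertices of $Y$.
\end{enumerate}
\end{definition}

The condition is vacuous for $k=0$, and it is preserved when $B$ is decreased. The next lemma is the heart of the paper. We fix a vertex $z$, and choose a list of neighbours of $z$ for each element $j$ of $P$. This list is too long to fit inside any small set that can be described by the later choices incomparable with $j$. So one of its members has many twins with respect to those choices.

\begin{lemma}\label{lem:ladder}
Let $P$ be an ordered poset on $[p]$. If some set $X$ carries a $(p,F,B)$-ladder with $B\ge7F$, then $G$ has a $P$-frame.
\end{lemma}
\begin{proof}
Fix the families $\cE_j(Y)$. By (L1), we have $F_j>5F_{j+1}$ and $F_j\ge L_j\ge g_j\ge\Gamma\ge4p$.

Let $I\subs[p]$ be closed downwards in $P$. A \emph{record} on $I$ assigns to each $j\in I$ an expander $(U_j,S_j)\in\cE_j(Y_j)$, with chosen graph $G_j$, and a sequence $Q_j$ of $M_j$ vertices of $S_j$. Here
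\[ Y_j=\{v\in X:\text{ for every }i\prec j,\ v\in U_i\text{ and $v$ is adjacent in $G_i$ to every vertex of }Q_i\}. \]
Once the entries below $j$ are known, there are at most $2^{F_j+M_jL_j}\le2^{2F_j}$ choices for entry $j$.

\medskip\noindent\emph{Small sets.}
Fix $j$, a record on $[j-1]$, and an expander $(U_j,S_j)\in\cE_j(Y_j)$. Given a set $W$ of at most $3\Gamma/4$ vertices, split $S_j$ into \emph{$W$-classes}: each vertex of $W\cap S_j$ forms a class by itself, and the others are grouped according to their neighbourhoods in $W$. There are at most $2^{|W|}+|W|\le2^{g_j}$ classes. Let $Z(W)$ be the union of the classes of size at most $2^{-4g_j}|S_j|$, so that $|Z(W)|\le2^{-3g_j}|S_j|$.

Let $J_j$ be the set of $i>j$ that are incomparable with $j$. By transitivity, $[j-1]\cup J_j$ is closed downwards. Consider all ways of extending our record to $[j-1]\cup J_j$ and choosing $x_i,y_i\in S_i$ for each $i\in J_j$. Each of them gives a set
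\begin{equation}\label{eq:W}
W=Q_1\cup\dots\cup Q_{j-1}\cup\{x_i,y_i:i\in J_j\}
\end{equation}
of size at most $\Gamma/4+2p\le3\Gamma/4$. Let $\cZ$ be the family of the resulting sets $Z(W)$. Its definition does not involve $Q_j$, and
\[ |\cZ|\le\prod_{i>j}2^{2F_i+2L_i}\le2^{5F_{j+1}}<2^{M_jg_j}. \]
For a sequence $Q$ of vertices of $S_j$, let $\cZ_Q$ consist of the members of $\cZ$ that contain $Q$. Let $C_Q$ be the set of vertices lying in more than $2^{-g_j}|\cZ_Q|$ members of $\cZ_Q$. Double counting gives $|C_Q|\le2^{-2g_j}|S_j|$.

\medskip\noindent\emph{A typical vertex.}
Call $z\in X$ \emph{bad} if for some $j$ and some record on $[j-1]$, one of the following holds:
\begin{itemize}
\item $z\in Y_j$, but $z$ lies in the set $U$ of no expander in $\cE_j(Y_j)$;
\item for some $(U_j,S_j)\in\cE_j(Y_j)$ and some sequence $Q$ of fewer than $M_j$ vertices of $S_j$, we have $z\in U_j$ and $N_{G_j}(z)\cap S_j\subs C_Q$.
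\end{itemize}
For each $j$ there are at most $2^{3F}$ records, then at most $2^F$ expanders, and then at most $2^F$ sequences $Q$. By (L2) and (E2), the number of bad vertices is at most $p2^{3F}(1+2^{2F})w<|X|$. Fix a vertex $z\in X$ that is not bad.

We build a record on $[p]$ in which $z\in U_j$ and $Q_j\subs N_{G_j}(z)$ for all $j$. Suppose that the first $j-1$ entries are chosen. Then $z\in Y_j$, so we can choose $(U_j,S_j)\in\cE_j(Y_j)$ with $z\in U_j$. Start with the empty sequence $Q$, and $M_j$ times append to it a vertex of $(N_{G_j}(z)\cap S_j)\sm C_Q$. Call the result $Q_j$. Each step divides $|\cZ_Q|$ by at least $2^{g_j}$, so no member of $\cZ$ contains $Q_j$. Note also that $|S_j|\ge2^{5g_j}$ by (E1), because $z$ has a neighbour in $S_j$.

\medskip\noindent\emph{The frame.}
We choose $x_j,y_j\in S_j$ for $j=p,p-1,\dots,1$. Define $W$ by \eqref{eq:W}, using our record and the vertices already chosen. Then $Z(W)$ belongs to the family $\cZ$ that was used to construct $Q_j$, so there is $x_j\in Q_j\sm Z(W)$. The $W$-class of $x_j$ has more than $2^{-4g_j}|S_j|\ge1$ vertices, and in particular it is disjoint from $W$. The vertices $x_i,y_i$ with $j\prec i$ lie in $Y_i\subs U_j$. By (E1), they have at most $2p2^{-5g_j}|S_j|\le2^{-4g_j}|S_j|$ neighbours in $S_j$ altogether, in the graph $G_j$. Choose $y_j$ in the class of $x_j$ that is not one of these neighbours.

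If $j\prec i$, then $x_i,y_i\in Y_i$ lie outside $S_j$, and in $G_j$ they are adjacent to $x_j$ and not to $y_j$. Now let $j<i$ be incomparable. By the choice made at step $j$, the vertices $x_j,y_j$ are different from $x_i,y_i$ and have the same neighbours among them. By the choice made at step $i$, the vertex $x_j\in Q_j$ is adjacent to both or neither of $x_i,y_i$. So all or none of the edges between the two sets are present. We get a $P$-frame by setting $(a_j,b_j)=(x_j,y_j)$ if $G_j=G$, and $(a_j,b_j)=(y_j,x_j)$ otherwise.
\end{proof}

\section{Proof of the comparability graph theorem}\label{sec:EH}

We want to multiply $g$ by a large constant $K$ while multiplying $E$ by only $K^\delta$. This is the case $k=0$, $\Psi=0$ of the next lemma. If it fails, then long blockades are absent, so restricted sets contain expanders. These supply one rung of a ladder. We then make the same attempt with a smaller constant, and each further failure supplies another rung.

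\begin{lemma}\label{lem:step}
Let $P$ be an ordered poset on $[p]$, let $0\le k\le p$ and $0<\delta<1$, and let $K$ be sufficiently large in terms of $p,k,\delta$. Let $G$ be a graph with no $P$-frame, let $\Psi$ be monotone, and let
\[ g\ge6\Gamma,\qquad K^2\le E\le\Gamma/K^2,\qquad w\ge1. \]
Suppose that every $\Psi$-critical set of size at least $w$ is $(g,E)$-good and carries a $(k,Eg/K^2,K^3Eg)$-ladder. Then every $K^\delta\Psi$-critical set of size at least $2^{K^3Eg}w$ is $(Kg,K^\delta E)$-good.
\end{lemma}
\begin{proof}
We use downward induction on $k$. If $k=p$, then by Lemma~\ref{lem:ladder} there is no $\Psi$-critical set of size at least $w$, and there is nothing to prove. So let $k<p$. Fix $\kappa\ge100$ such that the lemma holds with $k+1,\delta/4,\kappa$ in place of $k,\delta,K$. Put $m=\lceil24/\delta\rceil$, and let $K$ be large in terms of $p,\delta,\kappa$. Note that $\Gamma\ge K^4$ is then large as well.

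Suppose that $X$ is a counterexample to the conclusion. We may assume that $V(G)=X$. Put $L=Kg$ and $w_0=2^{-K^\delta EL}|X|$. Then $w_0\ge2^{K^2Eg}w$, and there is no $L$-restricted set of size at least $w_0$. Take $\tau$ from Lemma~\ref{lem:tau} with $s=\lceil w_0\rceil$, and let $\Phi=\Psi+E\tau$. For $i\ge0$, define
\[ g_i=\kappa^ig,\quad E_i=\kappa^{3+i\delta/4}E,\quad\lambda_i=\kappa^{m+4}E_i/E,\quad B_i=\kappa^3E_ig_i,\quad w_{i+1}=2^{4B_i}w_i. \]
Let $I$ be the least integer with $g_I\ge L$. Then
\begin{equation}\label{eq:last}
\lambda_I\le\kappa^{m+8}K^{\delta/4}\le K^\delta/10,\qquad 4\sum_{i<I}B_i\le\lambda_IEL,\qquad E_Ig_I\le\lambda_IEL.
\end{equation}

\begin{claim}
For $0\le i\le I$, every $\lambda_i\Phi$-critical set of size at least $w_i$ is $(g_i,E_i)$-good.
\end{claim}
\begin{proof}
The case $i=0$ follows from our hypothesis, since these sets are $\Psi$-critical. Suppose that the claim holds up to some $i<I$, and write $B=B_i$ and $F=E_ig_i/\kappa^2=B/\kappa^5$. It is enough to show that every $\lambda_i\Phi$-critical set $X'$ of size at least $2^{3B}w_i$ carries a $(k+1,F,B)$-ladder. Indeed, $\kappa^2\le E_i\le KE\le\Gamma/\kappa^2$, so we can then apply the lemma for $k+1$ with $\lambda_i\Phi,g_i,E_i,2^{3B}w_i$ in place of $\Psi,g,E,w$. Its conclusion is the claim for $i+1$.

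The new rung comes from an earlier stage. Put $(g',E',\lambda')=(g_{i-m},E_{i-m},\lambda_{i-m})$ if $i\ge m$, and $(g',E',\lambda')=(g,E,1)$ otherwise. In both cases, every $\lambda'\Phi$-critical set of size at least $w_i$ is $(g',E')$-good, and
\begin{equation}\label{eq:earlier}
g\le g'<L,\qquad\lambda_i\ge\kappa^6\lambda',\qquad Eg\le E'g'\le F/\kappa,\qquad\lambda_iEg'\ge\kappa B.
\end{equation}

Let $v=2^{-B}|X'|$, and consider any $Y\subs X'$ with $|Y|>v$. By Lemma~\ref{lem:critical}, $Y$ has a $\lambda'\Phi$-critical subset of size at least $2^{-2B/\kappa^6}|Y|=2^{-2F/\kappa}|Y|\ge w_i$. Hence $Y$ has a $g'$-restricted subset $R$ with $|R|\ge2^{-3F/\kappa}|Y|$. We have $|R|\ge w_0\ge2^{11(L+3)}$. Also $|R|\le2^Bv$, where $B\le K^3Eg\le L^2\le2^L$. So we can apply Lemma~\ref{lem:expander} to $R$ with $g'/6,L+3,v$ in place of $g,L,w$.

Suppose that it gives a blockade. The blocks have size at least $2^{-g'}v\ge2^{1-2B}|X'|\ge2s$. So Lemma~\ref{lem:tau} gives $Z\subs X'$ with $|Z|\ge2^{-2B}|X'|$ and $\tau(X')-\tau(Z)\ge g'/6-4\ge g'/7$. As $X'$ is $\lambda_i\Phi$-critical, we get $\lambda_iEg'/7\le2B$, which contradicts \eqref{eq:earlier}.

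Therefore $Y$ contains a $(g'/6,6L,v)$-expander $(U,S)$ with $|U|\ge|R|/4\ge2^{-F/2}|Y|$. Remove $U$ from $Y$ and repeat. After at most $\lceil B2^{F/2}\rceil\le2^F$ steps, at most $v$ vertices remain. This verifies (L2) for a rung with parameters $g'/6$, $6L$ and $F$.

The set $X'$ is $\Psi$-critical, so it also carries a $(k,Eg/K^2,B)$-ladder. We put the new rung in front of this ladder, with $M=\lfloor30E/K^2\rfloor+1\le31E/K^2$. Then $g'/6\ge\Gamma$ and
\[ M\le\frac\Gamma{4p},\qquad M\cdot\frac{g'}6>\frac{5Eg}{K^2},\qquad M\cdot6L\le\frac{186Eg}K\le F, \]
so (L1) holds as well.
\end{proof}

By Lemma~\ref{lem:critical}, $X$ has a $\lambda_I\Phi$-critical subset $X'$ such that $t=\log(|X|/|X'|)$ satisfies
\[ t\le\lambda_I\big(\Psi(X)-\Psi(X')\big)+2\lambda_IEL\le t/10+2\lambda_IEL. \]
Here we used that $X$ is $K^\delta\Psi$-critical. So $t\le3\lambda_IEL$, and \eqref{eq:last} gives $|X'|\ge2^{7\lambda_IEL}w_0\ge w_I$. By the claim, $X'$ has a $g_I$-restricted subset of size at least $2^{-\lambda_IEL}|X'|\ge w_0$. This subset is $L$-restricted, which is a contradiction.
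\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EH}]
We may assume that $\eps<1$. Take $P$ from Lemma~\ref{lem:frame}, and $K\ge2$ from Lemma~\ref{lem:step} with $k=0$ and $\delta=\eps$. Let $G$ be $H$-free and $\overline H$-free, so that $G$ has no $P$-frame. By Theorem~\ref{thm:BNSS}, there is $g_0=g_0(H,\eps)$ such that every non-empty subset of $V(G)$ is $(g_0,E_0)$-good, where $E_0=g_0/(6K^2)\ge K^2$. Put
\[ g_i=K^ig_0,\qquad E_i=K^{\eps i}E_0,\qquad w_i=2^{K^3E_ig_i}. \]
Then every set of size at least $w_i$ is $(g_i,E_i)$-good. Indeed, every set is critical for $\Psi=0$ and $w_{i+1}\ge w_i^2$, so the step from $i$ to $i+1$ is Lemma~\ref{lem:step} with $\Gamma=g_i/6$.

Take the least $i$ with $g_i\ge\log t+1$. Then $\log w_i=O_{H,\eps}((\log t)^{1+\eps})$. If $G$ has at least $w_i$ vertices, then it has a $g_i$-restricted set of size at least $2^{g_i}$. By Tur\'an's theorem, this contains a homogeneous set of size at least $2^{g_i-1}\ge t$.
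\end{proof}

\section{Proof of the embedding theorem}\label{sec:embed}

For an ordered poset $P$ on $[p]$, let $T_P$ be the tournament on $[p]$ in which, for $i<j$, we have $j\to i$ if $i\prec j$, and $i\to j$ otherwise. These are the \emph{poset tournaments} of Chudnovsky, Kim, Liu, Seymour and Thomass\'e~\cite{CKLST}. The \emph{backedge graph} of a tournament on $[N]$ joins $x<y$ when $y\to x$. Following Alon, Pach and Solymosi~\cite{APS}, we use it to pass from graphs to tournaments.

\begin{corollary}\label{cor:tournament}
For every ordered poset $P$ and $\eps>0$ there is $A$ such that for all $t\ge2$, every tournament on at least $2^{A(\log t)^{1+\eps}}$ vertices contains $T_P$ or a transitive tournament on $t$ vertices.
\end{corollary}
\begin{proof}
Reversing both orders of $P$ reverses every edge of $T_P$, and the cyclic triangle is a poset tournament. So there is an ordered poset $P_0$ such that $T_{P_0}$ contains $T_P$, its reverse, and a cyclic triangle. Apply Theorem~\ref{thm:ramsey} to $P_0$, and let $H$ be the comparability graph of the resulting ordered poset.

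Apply Theorem~\ref{thm:EH} to the backedge graph of our tournament. A homogeneous set spans a transitive tournament, so we may assume that vertices $v_1,v_2,\dots$ induce a copy of $H$ or $\overline H$, with $v_i$ playing the role of $i$. Colour each pair $i<j$ according to whether $v_i<v_j$, and take a copy of $P_0$ as in Theorem~\ref{thm:ramsey}. If its comparable and incomparable pairs had different colours, then $T_{P_0}$ would be transitive. So the vertices $v_i$ of this copy are increasing or decreasing. They then span $T_{P_0}$ or its reverse, and both contain $T_P$.
\end{proof}

A \emph{homomorphism} between digraphs is a map $\phi$ such that $u\to v$ implies $\phi(u)\to\phi(v)$. The next lemma explains why posets are relevant. It labels vertices by their surroundings in a distance colouring, in the spirit of H\"aggkvist and Hell~\cite{HH}.

\begin{lemma}\label{lem:universal}
For every $\Delta\ge2$ there is an ordered poset $P$ such that every acyclic digraph with maximum degree at most $\Delta$ has a homomorphism to $T_P$.
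\end{lemma}
\begin{proof}
Let $q=\Delta^{\Delta+2}$. The elements of $P$ are the pairs $(i,A)$ with $i\in[\Delta+1]$ and $A\subs[q]$, listed so that $i$ is non-decreasing. We set $(i,A)\prec(j,B)$ if $i<j$ and $A\subs B$.

Given the digraph, choose a proper colouring $h$ with values in $[\Delta+1]$, and a colouring $c$ with values in $[q]$ in which distinct vertices at undirected distance at most $\Delta+1$ have different colours. Let $A(u)$ be the set of colours $c(x)$, where $x$ is reachable from $u$ by a directed path along which $h$ decreases. We allow $x=u$. Map $u$ to $(h(u),A(u))$.

Consider an edge $u\to v$. If $h(u)>h(v)$, then $A(v)\subs A(u)$, so the edge is preserved. If $h(u)<h(v)$, it is enough to show that $c(u)\notin A(v)$. Otherwise there is a directed path of length at most $\Delta$ from $v$ to a vertex $x$ with $c(x)=c(u)$. Then $x=u$, and we have a directed cycle.
\end{proof}

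It remains to make the homomorphism injective. This has only a polynomial cost.

\begin{lemma}\label{lem:injective}
Let $m\ge n\ge2$ and $m>\Delta\ge1$. Every tournament $T$ on $m^{(2\Delta+3)^{\Delta+1}}$ vertices has a set $S$ of $m$ vertices with the following property. If a digraph $D$ with $n$ vertices and maximum degree at most $\Delta$ has a homomorphism to $T[S]$, then $T$ contains a copy of $D$.
\end{lemma}
\begin{proof}
Call $S\subs U$ \emph{flexible in $U$} if for every $X\subs S$ with $|X|\le\Delta$ and every $x\in S\sm X$, at least $n$ vertices of $U\sm X$ have the same outneighbours in $X$ as $x$. If $s\ge m$, then every set $U$ of size $s^{2\Delta+3}$ has a flexible subset of size $s$. Indeed, it suffices to consider $|X|=\Delta$, and for each such $X\subs U$ the condition fails for at most $2^\Delta n\le s^{\Delta+1}$ vertices $x$. So a random $s$-subset is not flexible with probability at most $s^{2\Delta+2}/(|U|-\Delta)<1$.

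Hence there are sets $S=S_0\subs S_1\subs\dots\subs S_{\Delta+1}=V(T)$, each flexible in the next, with $|S|=m$. Take a homomorphism from $D$ to $T[S]$, and split $V(D)$ into independent sets $V_1,\dots,V_{\Delta+1}$. For $i=1,\dots,\Delta+1$, we move the vertices of $V_i$ into $S_i$ one at a time. When we reach $v\in V_i$, the images of $v$ and its neighbours lie in $S_{i-1}$. So at least $n$ images for $v$ in $S_i$ keep the map a homomorphism, and we choose one that is not the image of another vertex. The final map is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\Delta\ge2$. Let $D$ be acyclic with $n$ vertices and maximum degree at most $\Delta$, and take $P$ from Lemma~\ref{lem:universal}. By Corollary~\ref{cor:tournament}, there is $m\ge n+\Delta$ with $\log m=O_{\Delta,\eps}((\log n)^{1+\eps})$ such that every $m$-vertex tournament contains $T_P$ or a transitive tournament on $n$ vertices. So $D$ has a homomorphism to every $m$-vertex tournament, and Lemma~\ref{lem:injective} gives $\vec r(D)\le m^{(2\Delta+3)^{\Delta+1}}$. The last statement follows because $r_\Delta(n)\ge n$.
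\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
In both cases, $V(D)$ has a partition $V_1\cup V_2$ such that the directed paths inside the parts have bounded length. For $\Delta\le5$, this holds because Haxell, Szab\'o and Tardos~\cite{HST} found a partition into two parts that induce components of bounded size.

Choose a colouring $c$ with $\Delta^2+1$ colours in which distinct vertices at distance at most $2$ have different colours. The \emph{type} of $u$ consists of its part, the length of a longest directed path in that part ending at $u$, the colour $c(u)$, and the set $c(N^+(u))$. We define a tournament on the possible types. Within each part, orient the edges transitively, in order of increasing path length. Between the parts, the type from $V_1$ sends the edge exactly when its set contains the colour of the type from $V_2$.

Then $D$ has a homomorphism to this tournament, which depends only on $\Delta$ and is the union of two transitive sets. Nguyen, Scott and Seymour~\cite{NSS6} proved that for every such tournament $T_0$ there is $C$ such that all tournaments on $n^C$ vertices contain $T_0$ or a transitive tournament on $n$ vertices. We finish with Lemma~\ref{lem:injective} as before.
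\end{proof}

\section{Proof of the converse}\label{sec:converse}

The proof of Theorem~\ref{thm:converse} has two steps. First, we show that a polynomial bound forces a large transitive subtournament in any tournament that receives no homomorphism from some acyclic digraph of bounded degree. We use lexicographic powers, as in the lower bounds of~\cite{CFLS,FHW}. We write $A\cplt B$ if every vertex of $A$ sends an edge to every vertex of $B$.

\begin{lemma}\label{lem:power}
Suppose that $r_{3\Delta+3}(n)\le n^C$ for all $n$. Let $R$ be a tournament whose largest transitive subtournament has $t$ vertices. If some acyclic digraph $D$ with maximum degree at most $\Delta$ has no homomorphism to $R$, then $|V(R)|\le(3t)^{2C}$.
\end{lemma}
\begin{proof}
Let $R^m$ be the tournament on $V(R)^m$ in which two sequences are compared at the first coordinate where they differ. A \emph{module} is the set of all sequences with a given prefix. If $x\to y\to z$ and $x,z$ lie in a module, then so does $y$. A \emph{funnel} consists of pairs $(u_1,v_1),(u_2,v_2),\dots$ with $u_i\cplt\{u_{i+1},v_{i+1}\}\cplt v_i$. If a module contains one pair of a funnel, then it contains all later pairs.

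Let $h=|V(D)|+|E(D)|$ and $\ell=(3t)^m$. We build a digraph $D^*$ from disjoint copies $D_1,\dots,D_\ell$ of $D$. For every edge $e=uv$ of a copy, add a funnel $Z_e$ consisting of $(u,v)$ and $(\ell+2)h$ new pairs. We use each new vertex of $Z_e$ at most once in the following steps.
\begin{itemize}
\item For all $i<j$, $e\in E(D_i)$ and $f\in E(D_j)$, add an edge from a new vertex of $Z_e$ to a new vertex of $Z_f$.
\item For $1<i<\ell$, add a funnel $Z_i$ with one pair for each $(e,f)\in E(D_{i-1})\times E(D_{i+1})$, followed by one pair for each $x\in V(D_i)$. For the pair $(u,v)$ of $(e,f)$, add edges $y\cplt\{u,v\}\cplt y'$, where $y$ and $y'$ are new vertices of $Z_e$ and $Z_f$. For the pair $(u,v)$ of $x$, add $u\to x\to v$.
\end{itemize}
Then $D^*$ has $O(h^2\ell^2)$ vertices and maximum degree at most $3\Delta+3$. To see that it is acyclic, order each funnel as $u_1,u_2,\dots,v_2,v_1$. List the copies $D_i$ in turn, each in a topological order, with the new vertices of $Z_e$ just after the tail of $e$. Finally, put the first half of $Z_i$ just before $D_i$ and the second half just after it.

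Suppose that $D^*$ is embedded in $R^m$. We show that for $j=0,\dots,m$, some $(3t)^{m-j}$ consecutive copies lie in a module $M$ with a prefix of length $j$. This is clear for $j=0$. Given $M$ for some $j<m$, split it into modules $M_a$, $a\in V(R)$, according to the next coordinate. As $D$ has no homomorphism to $R$, each of our copies $D_i$ has an edge $e_i$ inside some $M_{a_i}$, and then $Z_{e_i}\subs M_{a_i}$. So for $i<i'$ we have $a_i=a_{i'}$ or $a_i\to a_{i'}$. Hence the sequence $(a_i)$ consists of at most $t$ constant runs, and one of these has length at least $3(3t)^{m-j-1}$. For every interior index $i$ of this run, the funnel $Z_i$ forces $D_i$ into $M_{a_i}$. This completes the induction.

For $j=m$ the module is a single vertex, which is impossible. So $|V(R)|^m<\vec r(D^*)\le\big(O(h^2)(3t)^{2m}\big)^C$. Now take $m$-th roots and let $m\to\infty$.
\end{proof}

Second, we construct digraphs of bounded degree that force a given permutation. It is essential that the degree does not depend on the number of colours.

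\begin{lemma}\label{lem:pattern}
For every permutation $\pi$ of $[k]$ there is $\Delta$ such that for every $r$, some acyclic digraph $D$ with maximum degree at most $\Delta$ has the following property. For every proper colouring $c\colon V(D)\to[r]$, there are vertices $x_1,\dots,x_k$ such that for all $i<j$ we have $x_i\to x_j$, and $c(x_i)>c(x_j)$ if and only if $\pi(i)>\pi(j)$.
\end{lemma}
\begin{proof}
Let $\eta=1/(4k)$ and $b=k(2/\eta)^k$. For disjoint sets $B_1,\dots,B_k$ of equal size $M$, there is a family of tuples in $B_1\times\dots\times B_k$ that uses each element at most $b$ times and meets every product $A_1\times\dots\times A_k$ with $A_i\subs B_i$ and $|A_i|\ge\eta M$. Indeed, take $b$ independent random partitions into $M$ tuples. In each partition, reveal in turn the tuples through $\lceil\eta M/2\rceil$ elements of $A_1$. Each lies in the product with conditional probability at least $(\eta/2)^{k-1}$. So a given product is missed with probability at most $e^{-kM}$, and there are at most $2^{kM}$ products.

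Put $d=900k^4$ and $L=100k^4r$. The vertices of $D$ are the triples $v=(z,J,a)\in[k]^L\times[L]^d\times[2k]$. Add the edges $(z,J,a)\to(z,J,a')$ for $a<a'$. Write $z|_j$ for the prefix of $z$ of length $j$. For $u\in[k]^j$ with $j\ge1$, let $B_u$ be the set of pairs $(v,s)$ with $s\in[d]$, $J_s=j$ and $z|_j=u$. For every word $u$ of length less than $L$, take a family as above for $B_{u1},\dots,B_{uk}$. For each of its tuples $((v_1,s_1),\dots,(v_k,s_k))$, add the edges $v_i\to v_j$ for $i<j$. All edges increase in the lexicographic order, and the maximum degree is at most $\Delta=2k+dbk$.

Suppose that $c$ has no vertices $x_1,\dots,x_k$ as required. Let $\mu_u$ be the distribution of $c(v)$ for a uniformly random vertex whose word $z$ begins with $u$. As $c$ is proper, every colour has measure at most $1/(2k)$. So $[r]$ splits into intervals $I_{u,1}<\dots<I_{u,k}$, each of $\mu_u$-measure at least $1/(2k)$. For every $u$ of length less than $L$, there must be an $i$ such that fewer than $\eta|B_{ui}|$ pairs $(v,s)\in B_{ui}$ have $c(v)\in I_{u,\pi(i)}$. Fix one such $i$, and put $I(ui)=I_{u,\pi(i)}$ and $I(ui')=\emptyset$ for $i'\ne i$.

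Choose $v=(z,J,a)$, $s\in[d]$ and $j\in[L]$ uniformly and independently. Conditioned on $z|_{J_s}=u$, the pair $(v,s)$ is uniform in $B_u$. Hence
\[ p_1:=\Pr\big[c(v)\in I(z|_{J_s})\big]\le\eta/k=1/(4k^2). \]
The vectors $\mu_{z|_0},\dots,\mu_{z|_L}$ form a martingale in the Euclidean unit ball. So $\EE\|\mu_{z|_j}-\mu_{z|_{j-1}}\|_2^2\le1/L$, and therefore $\EE\|\mu_{z|_j}-\mu_{z|_{j-1}}\|_1\le\sqrt{r/L}$. It follows that
\[ p_2:=\Pr\big[c(v)\in I(z|_j)\big]=\EE\,\mu_{z|_j}(I(z|_j))\ge\EE\,\mu_{z|_{j-1}}(I(z|_j))-\sqrt{r/L}\ge\frac1{2k^2}-\frac1{10k^2}. \]

On the other hand, for fixed $z$, the intervals $I(z|_{J_1}),\dots,I(z|_{J_d})$ are independent samples of $I(z|_j)$. By the Dvoretzky--Kiefer--Wolfowitz inequality~\cite{M}, the uniform distance between a distribution function and its empirical version from $d$ samples exceeds $y$ with probability at most $2e^{-2dy^2}$. So this distance has expectation at most $1.5/\sqrt d$. Apply this to the two endpoints of our intervals, written in the form $[\alpha,\beta)$. We get
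\[ \EE_J\max_{x\in[r]}\Big|\Pr_s\big[x\in I(z|_{J_s})\big]-\Pr_j\big[x\in I(z|_j)\big]\Big|\le\frac3{\sqrt d}=\frac1{10k^2}. \]
Taking $x=c(v)$ gives $p_2-p_1\le1/(10k^2)$, which contradicts the bounds above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $H$ be the permutation graph of $\pi$, take $\Delta$ from Lemma~\ref{lem:pattern}, and suppose that $r_{3\Delta+3}(n)\le n^C$. Let $G$ be an $H$-free graph on $[r]$, and let $R$ be the tournament with backedge graph $G$. The digraph $D$ from Lemma~\ref{lem:pattern} has no homomorphism to $R$, as the images of $x_1,\dots,x_k$ would induce $H$ in $G$. By Lemma~\ref{lem:power}, $R$ has a transitive subtournament on $t\ge r^{1/(2C)}/3$ vertices. List these vertices in their transitive order. By the Erd\H{o}s--Szekeres theorem, the list has a monotone subsequence of length at least $\sqrt t$, and this is a homogeneous set in $G$.
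\end{proof}

\end{document}
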